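\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathbf i}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Tail and moment estimates for chaoses generated by general symmetric random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two-sided estimates for tails and moments of polynomial chaoses of any order generated by independent symmetric random variables, with no assumption on the shape of their distributions. The estimates are deterministic. The constants depend only on the order, on one exponent $q>2$, and on a bound for the ratio of the $L_q$ and $L_2$ norms of the variables. For the tail estimate such a moment condition is also necessary. The method applies as well to chaoses generated by independent unconditional log-concave vectors.\\

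2020 AMS Classification: Primary 60E15
\end{abstract}

\section{Introduction}

Given a real array $A=(a_{i_1,\ldots,i_d})$ and independent symmetric random variables $X_i^j$, consider the decoupled chaos of order $d$,
\begin{equation}\label{chaos}
S=\sum_{i_1,\ldots,i_d=1}^n a_{i_1,\ldots,i_d}X^1_{i_1}\cdots X^d_{i_d}.
\end{equation}
We want to describe the moments $\|S\|_p=(\E|S|^p)^{1/p}$ and the tails of $S$ through the coefficients and the one-dimensional distributions, up to constants independent of $A$, $n$ and $p$.

For $d=1$, Lata{\l}a \cite{L97} found a moment formula valid for all distributions. For $d\ge2$, the results of this precision known to us all restrict the shape of the tails. Gaussian chaoses of every order were treated in \cite{L06}. The estimate of Gluskin and Kwapie\'n \cite{GK} for log-concave tails was extended to $d=2$ in \cite{L99} and to $d=3$ by Adamczak and Lata{\l}a \cite{AL}, who also handled exponential variables in all orders. Kolesko and Lata{\l}a \cite{KL} settled the case of log-convex tails. Recently Meller \cite{M26} proved the formula of \cite{AL} for every $d$. Building on his work on $d=2$ \cite{M19}, he also extended it to variables with regular moment growth, that is,
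\begin{equation}\label{regular}
\|X_i^j\|_{2p}\le C\|X_i^j\|_p<\infty\qquad\text{for all }p\ge1 .
\end{equation}
Zhao \cite{Z} transferred these estimates to coefficients in Banach spaces. Outside these classes there are Rosenthal-type inequalities \cite{GLZ}, whose two sides differ by a factor growing with $p$, and upper bounds for particular heavy-tailed or sparse laws \cite{BS,DW}.

In this paper we remove the restrictions on the shape of the tails, for every $d$. We assume only that $\|X_i^j\|_q\le\alpha\|X_i^j\|_2$ for a single $q>2$. Theorem \ref{tails} gives two-sided tail estimates, and Proposition \ref{necessary} shows that its hypothesis is necessary. Theorem \ref{moments} gives two-sided moment estimates; for identically distributed variables it covers every symmetric law of finite variance. The proof makes little use of independence within the sequences $(X_i^j)_i$, and so it also applies to unconditional log-concave vectors (Theorem \ref{logconcave}). Unlike those of \cite{L97}, our constants depend on $q$ and $\alpha$. Proposition \ref{example} shows that the natural formula with distribution-free constants is false already for $d=2$.

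We state everything for decoupled chaoses. By the inequalities of de la Pe\~na and Montgomery-Smith \cite{dlPMS}, Theorems \ref{tails} and \ref{moments} carry over to undecoupled chaoses whose coefficients are symmetric and vanish on the diagonals. By \cite[Proposition 1.2]{AL}, moment estimates for tetrahedral polynomials follow as well.

The proof is an induction on $d$, in which a supremum over a product of sets is controlled by adding independent noise to the parameters. This idea appears in the entropy bounds of \cite{L06,AL}, and in variational form in \cite{AA,M26}. In \cite{M26} the noise is Gaussian and the variables are then compared with products of subgaussian ones, which is impossible without all moments. We use noise with polynomial tails instead. We combine it with a centering procedure (Lemma \ref{centering}), after which H\"older's inequality with fixed exponents suffices.

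Sections \ref{notation} and \ref{results} contain the notation and the statements. The three theorems mentioned above are derived from one general estimate. Its lower half is proved in Section \ref{lowersec} and its upper half in Section \ref{uppersec}, using the tools of Section \ref{prelim}. Section \ref{deduction} deduces the three theorems, and Section \ref{optimality} proves the two propositions.

\section{Definitions and notation}\label{notation}

Let $[n]=\{1,\ldots,n\}$. For $I\subset[d]$, let $P_I$ be the family of partitions of $I$ into nonempty sets. An \emph{$I$-array} is a real array indexed by $\ii_I=(i_j)_{j\in I}\in[n]^I$. We write $\ip{\cdot}{\cdot}$ and $|\cdot|$ for the Euclidean scalar product and norm of arrays. A \emph{slice} in direction $j$ is the array obtained by fixing $i_j$. More generally, $A_{\ii_I}$ is the $I^c$-array obtained from $A$ by fixing $\ii_I$.

If $x$ is an $I$-array, $y$ is a $J$-array and $I\cap J=\emptyset$, then $x\otimes y$ is the $(I\cup J)$-array with entries $x_{\ii_I}y_{\ii_J}$. We regard $X^j=(X_i^j)_{i\le n}$ as a $\{j\}$-array and put $X^I=\bigotimes_{j\in I}X^j$. Thus $S=\ip{A}{X^{[d]}}$.

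For $p\ge2$ and $I\ne\emptyset$, let $W_p^I$ be the set of $I$-arrays $x$ such that $|x|^2\le p$ and every slice of $x$, in every direction, has Euclidean norm at most one. Given sets $K=(K_1,\ldots,K_d)$ in $\R^n$, put
\[
K_{\{j\}}=K_j,\qquad K_J=W_p^J\quad\text{if }\#J\ge2 .
\]
For an $I$-array $B$ define
\[
\tn{B}_{K,p}=\max_{\mathcal J\in P_I}\ \sup\Big\{\Big\langle B,\bigotimes_{J\in\mathcal J}x^J\Big\rangle\colon x^J\in K_J\text{ for }J\in\mathcal J\Big\}.
\]
If $I=\emptyset$, then $B$ is a number and we set $\tn{B}_{K,p}=|B|$.

For independent symmetric variables our assumption is
\begin{equation}\label{ass}
\|X_i^j\|_2=1,\qquad \|X_i^j\|_q\le\alpha\qquad\text{for all }i,j,
\end{equation}
where $q>2$ is fixed. Set
\[
\hat N_i^j(t)=\begin{cases}t^2&\text{for }|t|\le1,\\ 1-\ln\p(|X_i^j|\ge|t|)&\text{for }|t|>1.\end{cases}
\]
We write $\tn{B}_p$ for $\tn{B}_{K,p}$ when
\begin{equation}\label{Kj}
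K_j=\Big\{x\in\R^n\colon\sum_i\hat N_i^j(x_i)\le p\Big\}.
\end{equation}
For example, when $d=2$, $\tn{A}_p$ is the larger of the two numbers
\[
\sup\Big\{\sum_{ij}a_{ij}x_iy_j\colon \sum_i\hat N^1_i(x_i)\le p,\ \sum_j\hat N^2_j(y_j)\le p\Big\},
\]
\[
\sup\Big\{\sum_{ij}a_{ij}x_{ij}\colon \sum_{ij}x_{ij}^2\le p,\ \max_i\sum_jx_{ij}^2\le1,\ \max_j\sum_ix_{ij}^2\le1\Big\}.
\]
These norms are simplified versions of those introduced in \cite{AL}: the distributions enter only through the one-element blocks.

A set of arrays is \emph{solid} if, together with $x$, it contains every $y$ such that $|y_{\ii}|\le|x_{\ii}|$ for all $\ii$. A random vector $Y$ is \emph{unconditional} if it has the law of $(\varepsilon_i|Y_i|)_i$, where the $\varepsilon_i$ are independent random signs, independent of $Y$. If $\lambda_i\in[-1,1]$ are functions of $|Y_1|,\ldots,|Y_n|$, the contraction principle \cite[Theorem 4.4]{LT} then gives
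\[
\Big\|\sum_i\lambda_ia_iY_i\Big\|_p\le\|\ip aY\|_p,\qquad
\p\Big(\Big|\sum_i\lambda_ia_iY_i\Big|\ge t\Big)\le2\p(|\ip aY|\ge t).
\]
We denote by $Z_p(Y)$ the compact convex set with support function $a\mapsto\|\ip aY\|_p$. For any array $x$ we put
\[
\Psi(x)=\sum_{\ii}\ln(1+x_{\ii}^2).
\]

The letter $L$ stands for positive constants that may change from one occurrence to the next. They depend only on $d$, $q$ and $\alpha$, with the parameter $\beta$ of Theorem \ref{general} in place of $\alpha$ where appropriate. We write $u\sim v$ if $u/L\le v\le Lu$.

\section{Main results}\label{results}

In the first two theorems the variables $X_i^j$ are independent, symmetric and satisfy \eqref{ass}, and $d\ge1$ is arbitrary.

\begin{thm}\label{tails}
For every $p\ge2$,
\begin{align}
\p\big(|S|\ge L^{-1}\tn{A}_p\big)&\ge e^{-Lp},\label{taillow}\\
\p\big(|S|>L\tn{A}_p\big)&\le Le^{-(1-2/q)p}.\label{tailup}
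\end{align}
\end{thm}

\begin{thm}\label{moments}
For every $p\ge2$, with the convention $0\cdot\infty=0$,
\begin{equation}\label{mom}
\|S\|_p\sim\sum_{I\subset[d]}\Big(\sum_{\ii_I}\tn{A_{\ii_I}}_p^p\prod_{j\in I}\|X^j_{i_j}\|_p^p\Big)^{1/p}.
\end{equation}
\end{thm}

\begin{rem}
Suppose that all $X_i^j$ have the same symmetric law, of variance one. Then \eqref{mom} holds with constants depending only on $d$ and on this law, without further assumptions. Indeed, if \eqref{ass} fails for all $q$ and $\alpha$, and $A\neq0$, then both sides are infinite for $p>2$ and comparable to $|A|$ for $p=2$. By symmetrization, Theorem \ref{moments} also holds for centered variables that are not symmetric.
\end{rem}

\begin{rem}
The term $I=\emptyset$ in \eqref{mom} is $\tn{A}_p$. Under \eqref{regular} the moments of $S$ also grow regularly (see \cite[Section 3]{Z}). Theorem \ref{tails} and the Paley--Zygmund inequality then show that $\|S\|_p$ is comparable to $\tn{A}_p$. Up to normalization our sets $K_J$ lie in the corresponding sets of \cite{AL,M26}, so this recovers the upper bounds of those papers. Conversely, the relation $\|S\|_p\sim\tn{A}_p$ for $d=n=1$ forces \eqref{regular}, because $\tn{1}_{2p}\le e^2\|X_1^1\|_p$. Additional terms are therefore unavoidable in general. Their form is modelled on \cite{GLZ,KL}.
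\end{rem}

The moment assumption in Theorem \ref{tails} is necessary, and the exponent $1-2/q$ cannot be increased.

\begin{prop}\label{necessary}
Let $X_1,X_2,\ldots$ be i.i.d.\ symmetric variables of variance one. Suppose that for some $q>2$ and $C\ge1$, inequality \eqref{tailup} holds with $d=1$ and $L=C$, for all $n$, $A$ and $p\ge2$. Then for each $2\le u<q$ the norm $\|X_1\|_u$ is bounded by a number depending only on $C$, $q$ and $u$.
\end{prop}

The next result allows dependent coordinates.

\begin{thm}\label{logconcave}
Let $X^1,\ldots,X^d$ be independent unconditional log-concave vectors whose coordinates have variance one. For $p\ge2$ let $K_j=Z_p(X^j)$. Then $\|S\|_p\sim\tn{A}_{K,p}$, with constants depending only on $d$.
\end{thm}

One would like a version of Theorem \ref{moments} with constants depending only on $d$. For $S=\sum a_{ij}X_iY_j$ the natural candidate is
\[
R_p=\sup_{x\in Z_p(X),\,y\in Z_p(Y)}\sum_{ij}a_{ij}x_iy_j
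+\Big\|\sum_{ij}a_{ij}X_iY_j^{(i)}\Big\|_p+\Big\|\sum_{ij}a_{ij}X_i^{(j)}Y_j\Big\|_p ,
\]
where $X^{(j)}$ and $Y^{(i)}$ are independent copies of $X$ and $Y$. It involves no normalization, and only sums of independent variables, to which \cite{L97} applies. This candidate fails.

\begin{prop}\label{example}
There is an absolute constant $c>0$ such that for every $p\ge3$ one can find a matrix $A\ne0$ and bounded nondegenerate i.i.d.\ symmetric variables $X_i,Y_j$ with $\|S\|_p\ge c\sqrt p\,(\ln p)^{-3/2}R_p$.
\end{prop}

We do not know whether some other explicit formula holds with distribution-free constants.

We now state the estimate behind the three theorems. Fix $p\ge2$, $q>2$ and $\beta\ge1$. Let $Y$ be an unconditional vector in $\R^n$ and let $T\subset\R^n$ be compact and solid. We call the pair $(Y,T)$ \emph{admissible} if
\begin{itemize}
\item[(A1)] $\E|Y_i|\ge1/\beta$ for all $i$, and $\E\prod_{i\in F}|Y_i|^q\le\beta^{\#F}$ for all $F\subset[n]$;
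\item[(A2)] $\beta^{-1}\|\ip aY\|_{2p}\le\sup_{x\in T}\ip ax\le\beta\|\ip aY\|_p$ for all $a\in\R^n$;
\item[(A3)] $\Psi(x)\le\beta p$ for all $x\in T$.
\end{itemize}
These conditions concern a single value of $p$.

\begin{thm}\label{general}
If $X^1,\ldots,X^d$ are independent and the pairs $(X^j,K_j)$ are admissible, then
\[
\|S\|_{2p}\sim\|S\|_p\sim\tn{A}_{K,p}.
\]
\end{thm}

\section{Proof of the lower bound in Theorem \ref{general}}\label{lowersec}

\begin{lem}\label{block}
Let $X^j$, $j\in I$, be independent unconditional vectors with $\E|X^j_i|\ge1/\beta$. Then $\ip Bx\le L\|\ip B{X^I}\|_p$ for every $I$-array $B$ and every $x\in W_p^I$.
\end{lem}

\begin{proof}
For vectors of independent signs this is the part of \cite[Theorem 3.1]{AL} that corresponds to the one-block partition. In general, Jensen's inequality and the contraction principle give
\[
\|\ip a{X^j}\|_p\ge\Big\|\sum_ia_i\varepsilon_i\E|X_i^j|\Big\|_p\ge\beta^{-1}\|\ip a\varepsilon\|_p .
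\]
Applying this conditionally, we replace the vectors $X^j$ by signs one at a time.
\end{proof}

By the lemma and (A2), $|\ip Bx|\le L\|\ip B{X^J}\|_p$ for every nonempty $J$ and $x\in K_J$. We apply this to the blocks of a partition $\mathcal J\in P_I$ in turn, each time conditioning on the remaining random vectors. This yields
\begin{equation}\label{lower}
\tn{B}_{K,p}\le L\|\ip B{X^I}\|_p\qquad\text{for every $I$-array }B.
\end{equation}

\section{Preliminary facts}\label{prelim}

Throughout the rest of the paper we put
\[
r=\frac{2+q}2,\qquad \frac1s=\frac12-\frac1r,\qquad \gamma=1-\frac rq .
\]
Thus $2<r<q$, $2<s<\infty$ and $\gamma>0$.

\subsection{Splitting off large coordinates}

Let $Y$ be an unconditional vector satisfying (A1). For $v\in[0,\infty)^n$ with support $F$, let
\[
\pi(v)=\p(Y_i\ge v_i\text{ for all }i\in F).
\]
By unconditionality and contraction,
\begin{equation}\label{pi}
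\pi(v)^{1/p}\sum_i|a_i|v_i\le\Big\|\sum_{i\in F}|a_i|Y_i\Big\|_p\le\|\ip aY\|_p\qquad\text{for all }a\in\R^n.
\end{equation}

Fix weights $\zeta_i\in[0,1]$ with $\sum_i\zeta_i\le p$. For $y\in\R^n$ define
\[
y_i'=y_i\ind{\zeta_i|y_i|^r\le1},\qquad y''=y-y'.
\]
If $y_i''\ne0$, then $|y_i|>1$, and we let $v_i(y)$ be the largest of the numbers $1,2,4,\ldots$ that does not exceed $|y_i|$. Otherwise we put $v_i(y)=0$. Thus $|y_i''|\le2v_i(y)$. Finally, let $\kappa(y)=-\ln\pi(v(y))$.

\begin{lem}\label{splitting}
We have
\[
\E\exp\Big(\sum_i\zeta_i|Y_i'|^r\Big)\le e^{Lp}\qquad\text{and}\qquad\E e^{\gamma\kappa(Y)}\le e^{Lp}.
\]
\end{lem}

\begin{proof}
By (A1) and H\"older's inequality, $\E\prod_{i\in F}|Y_i|^r\le\beta^{\#F}$. Since $e^u\le1+2u$ on $[0,1]$, the first expectation is at most
\[
\E\prod_i(1+2\zeta_i|Y_i|^r)\le\prod_i(1+2\beta\zeta_i)\le e^{2\beta p}.
\]

If $v$ has support $F$, then $\p(v(Y)=v)\le2^{\#F}\pi(v)$, and Markov's inequality gives $\pi(v)\le\prod_{i\in F}\beta v_i^{-q}$. Every nonzero value $v_i$ of $v_i(Y)$ is a power of two with $v_i^{-r}<2^r\zeta_i$. The sum of $v_i^{-r}$ over these values is therefore at most $2^{r+1}\zeta_i$. Since $q(1-\gamma)=r$, summation over the possible values of $v(Y)$ gives
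\[
\E e^{\gamma\kappa(Y)}\le\sum_v2^{\#F}\pi(v)^{1-\gamma}\le\sum_v\prod_{i\in F}2\beta v_i^{-r}\le\prod_i(1+2^{r+2}\beta\zeta_i)\le e^{Lp}.\qedhere
\]
\end{proof}

\subsection{Random shifts}\label{shifts}

Let $I_1,\ldots,I_k$ be disjoint nonempty subsets of $[d]$. For $l\le k$, let $T_l$ be a compact symmetric set of $I_l$-arrays on which $\Psi\le\beta p$. Let $Y$ be a random vector and $H$ a Borel set with $\p(Y\in H)\ge e^{-Lp}$. Let $Y^*$ have the law of $Y$ conditioned on $Y\in H$, and let $x^l=x^l(Y^*)\in T_l$ be Borel functions of $Y^*$.

Take $I_l$-arrays $\xi^l_t$, for $l\le k$ and $t\le k+1$, whose entries are independent of one another and of $Y,Y^*$, and have density
\[
f(u)=c_s(1+u^2)^{-s}.
\]
These entries are symmetric and have a finite $s$-th moment. Write $x=(x^l)_{l\le k}$ and $\xi_t=(\xi_t^l)_{l\le k}$, and put
\[
\Theta_t=x+\xi_t,\qquad\Theta=(\Theta_1,\ldots,\Theta_{k+1}).
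\]
The next lemma allows us to treat $\Theta$ as a constant, at the price of passing from $L_1$ to $L_p$.

\begin{lem}\label{change}
For every Borel function $g$,
\[
\E|g(Y^*,\Theta)|\le L\sup_\theta\|g(Y,\theta)\|_p .
\]
\end{lem}

\begin{proof}
We first check that
\begin{equation}\label{chi}
\int\frac{f(u-z)^2}{f(u)}\,du\le(1+z^2)^L\qquad\text{for }z\in\R.
\end{equation}
Let $\varphi(u)=f(u-z)/f(u)$. If $|z|\le1$, then $|\varphi-1|\le L|z|$, because $|(\ln f)'|\le s$. The integral then equals $1+\int(\varphi-1)^2f\le1+Lz^2$. If $|z|>1$, we use $1+u^2\le2(1+z^2)(1+(u-z)^2)$ and bound the integral by $\sup\varphi\le(1+z^2)^{2s}$.

Let $\rho$ be the density of the law of $(Y^*,\Theta)$ with respect to the law of $(Y,(\xi_t)_t)$. Applying \eqref{chi} to each entry, we get
\[
\|\rho\|_2^2\le\p(Y\in H)^{-1}\sup_{y\in H}\exp\Big(L(k+1)\sum_l\Psi(x^l(y))\Big)\le e^{Lp}.
\]
As $\|\rho\|_1=1$, it follows that $\|\rho\|_{p/(p-1)}\le\|\rho\|_2^{2/p}\le L$. H\"older's inequality and Fubini's theorem finish the proof.
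\end{proof}

\subsection{Centering of tensor products}

We keep the setting of Section \ref{shifts}. For $J\subset[k]$ write $x^{\otimes J}=\bigotimes_{l\in J}x^l$. The following lemma extends to any number of factors the two-step recentering of \cite[Lemma 7.1]{AL}. Its algebra is that of Appell polynomials.

\begin{lem}\label{centering}
There are random arrays $Z$ and $c_J$, $\emptyset\ne J\subset[k]$, all Borel functions of $\Theta$, such that
\begin{itemize}
\item[{\rm(i)}] $c_J$ takes values in $L\conv\{z^{\otimes J}\colon z^l\in T_l\text{ for }l\in J\}$;
\item[{\rm(ii)}] $\E(Z\mid Y^*,\xi_1,\ldots,\xi_k)=x^{\otimes[k]}+\sum_{J\ne\emptyset}c_J\otimes x^{\otimes[k]\setminus J}$;
\item[{\rm(iii)}] $\|\ip MZ\|_s\le L|M|$ for every deterministic array $M$.
\end{itemize}
\end{lem}

\begin{proof}
For a random array $U$ let $m(U)=\sup_{|M|\le1}\|\ip MU\|_s$. This functional is subadditive and does not increase under conditional expectation. The inequalities of Khintchine and Minkowski give $m(\xi_t^l)\le L$. Moreover,
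\begin{equation}\label{mult}
m(U\otimes U')\le m(U)m(U')\qquad\text{for independent }U,U'.
\end{equation}
To see this, let $M_\ii$ be obtained from $M$ by fixing the indices of $U'$. Conditioning on $U$ and using the triangle inequality in $L_{s/2}$, we get
\[
\|\ip M{U\otimes U'}\|_s^2\le m(U')^2\Big\|\sum_\ii\ip{M_\ii}U^2\Big\|_{s/2}\le m(U')^2m(U)^2|M|^2 .
\]

Let $\mathcal F_t=\sigma(\Theta_1,\ldots,\Theta_t)$. Put $c_\emptyset=1$ and define recursively
\[
c_J=-\sum_{G\subsetneq J}c_G\otimes\E\big(x^{\otimes J\setminus G}\mid\mathcal F_{\#J}\big).
\]
Then $c_J$ is $\mathcal F_{\#J}$-measurable. Choosing versions of the conditional expectations with values in the corresponding convex hulls, we obtain (i) by induction. For $z=(z^1,\ldots,z^k)$ set
\[
V_J(z)=\sum_{G\subset J}c_G\otimes z^{\otimes J\setminus G}.
\]
By construction, $\E(V_J(x)\mid\mathcal F_{\#J})=0$ for $J\ne\emptyset$. Expanding the products gives
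\begin{equation}\label{appell}
V_J(\Theta_t)=V_J(x+\xi_t)=\sum_{G\subset J}V_G(x)\otimes\xi_t^{\otimes J\setminus G}.
\end{equation}

We claim that $m(V_J(x))\le L$ for all $J$. This is clear for $J=\emptyset$. Let $t=\#J\ge1$, assume the claim for smaller sets, and put $\Delta=V_J(\Theta_t)-V_J(x)$. For $G\subsetneq J$ the array $V_G(x)$ is a function of $Y^*,\xi_1,\ldots,\xi_{t-1}$, so it is independent of $\xi_t$. Hence $m(\Delta)\le L$, by \eqref{mult} and \eqref{appell}. Now $V_J(\Theta_t)$ is $\mathcal F_t$-measurable and $\E(V_J(x)\mid\mathcal F_t)=0$. Therefore
\[
V_J(x)=\E(\Delta\mid\mathcal F_t)-\Delta,
\]
and $m(V_J(x))\le2m(\Delta)$. This proves the claim.

Take $Z=V_{[k]}(\Theta_{k+1})$. The arrays $\xi^l_{k+1}$ are centered, mutually independent, and independent of $Y^*,\xi_1,\ldots,\xi_k$. So \eqref{appell} with $t=k+1$ gives (ii). Together with \eqref{mult} and the claim, it also gives (iii).
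\end{proof}

\section{Proof of the upper bound in Theorem \ref{general}}\label{uppersec}

We abbreviate $\tn{\cdot}_{K,p}$ to $\tn{\cdot}$ and argue by induction on $d$. For $d=1$ the theorem is (A2). Let $d\ge2$ and assume it in all smaller orders.

Put $Y=X^d$ and $\Phi(y)=\|\ip A{X^{[d-1]}\otimes y}\|_p$, so that $\|\Phi(Y)\|_p=\|S\|_p$. Minkowski's integral inequality and (A2) give
\begin{equation}\label{doubling}
\|\Phi(Y)\|_{2p}\le\big\|(\E_Y|S|^{2p})^{1/2p}\big\|_p\le\beta^2\|S\|_p .
\end{equation}
The induction hypothesis gives $\|S\|_{2p}\le L\|\Phi(Y)\|_{2p}$, so $\|S\|_{2p}\sim\|S\|_p$.

It remains to show that $\|S\|_p\le L\tn A$. We will use the induction hypothesis in the following form. Let $\emptyset\ne I\subsetneq[d]$ and $\mathcal J\in P_I$, and let $u$ be a convex combination of products $\bigotimes_{J\in\mathcal J}x^J$ with $x^J\in K_J$. Then
\begin{equation}\label{IH}
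\|\ip A{u\otimes X^{I^c}}\|_p\le L\tn A ,
\end{equation}
because $\mathcal J$ and any partition of $I^c$ together form a partition of $[d]$.

We first prove a weaker bound.

\begin{lem}\label{weak}
For every $[d]$-array $A$ we have $\|S\|_p\le L(\tn A+\sqrt p\,|A|)$.
\end{lem}

\begin{proof}
We may assume that $|A|=1$. Let $A_i$ be the slices of $A$ in direction $d$, so that $\sum_i|A_i|^2=1$. We split $Y$ as in Lemma \ref{splitting}, with $\zeta_i=\min(1,p|A_i|^2)$.

\paragraph{Step 1}
By \eqref{doubling} and the Paley--Zygmund inequality applied to $\Phi(Y)^p$,
\[
\p\big(\Phi(Y)\ge\|S\|_p/2\big)\ge e^{-Lp}.
\]
We estimate $\Phi(y)$ by the induction hypothesis and select the partition that is most likely to give the maximum on this event. We obtain $\{I_1,\ldots,I_k\}\in P_{[d-1]}$, a Borel set $H$ with $\p(Y\in H)\ge e^{-Lp}$, and arrays $x^l(y)\in K_{I_l}$ such that
\begin{equation}\label{select}
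\|S\|_p\le L\ip A{x^1(y)\otimes\cdots\otimes x^k(y)\otimes y}\qquad\text{for }y\in H.
\end{equation}
We choose the $x^l(y)$ from countable dense sets, so that they are Borel functions of $y$.

By Lemma \ref{splitting} and Markov's inequality, we can shrink $H$, keeping at least half of its probability, so that
\begin{equation}\label{good}
\kappa(y)\le Lp\quad\text{and}\quad\sum_i\zeta_i|y_i'|^r\le Lp\qquad\text{for }y\in H.
\end{equation}
If $\zeta_i=1$ then $|y_i'|\le1$, and otherwise $|A_i|^2=\zeta_i/p$. Hence
\begin{equation}\label{light}
\sum_i|A_i|^2|y_i'|^r\le L\qquad\text{for }y\in H.
\end{equation}
By \eqref{pi}, \eqref{good} and (A2), for all $y\in H$ and $a\in\R^n$,
\[
|\ip a{y''}|\le2e^{\kappa(y)/p}\|\ip aY\|_p\le L\sup_{z\in K_d}\ip az .
\]
So the contribution of $y''$ to the right-hand side of \eqref{select} is at most $L\tn A$.

We have $\Psi\le\beta p$ on every $K_{I_l}$, by (A3) for one-element blocks and by $\Psi(x)\le|x|^2$ for the others. We are thus in the setting of Section \ref{shifts} with $T_l=K_{I_l}$. Write $U=(Y^*)'$. Averaging \eqref{select} and using Lemma \ref{centering}(ii), we get
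\begin{equation}\label{expansion}
\|S\|_p\le L\Big(\tn A+\sum_{J\ne\emptyset}\E\big|\ip A{c_J\otimes x^{\otimes[k]\setminus J}\otimes U}\big|+\E|\ip A{Z\otimes U}|\Big).
\end{equation}

\paragraph{Step 2}
Fix $J\ne\emptyset$ and let $I=\bigcup_{l\in J}I_l$. By \eqref{lower}, the corresponding term in \eqref{expansion} is at most $L\,\E g(Y^*,\Theta)$, where
\[
g(y,\theta)=\big\|\ip A{c_J(\theta)\otimes X^{[d-1]\setminus I}\otimes y'}\big\|_p .
\]
For every $\theta$, the contraction principle, Lemma \ref{centering}(i) and \eqref{IH} give
\[
\|g(Y,\theta)\|_p\le\|\ip A{c_J(\theta)\otimes X^{I^c}}\|_p\le L\tn A .
\]
By Lemma \ref{change}, the sum over $J$ in \eqref{expansion} is at most $L\tn A$.

\paragraph{Step 3}
Write $\ip A{Z\otimes U}=\sum_ib_i(\Theta)U_i$, where $b_i(\Theta)=\ip{A_i}Z$. Define
\[
\sigma(y,\theta)=\Big(\sum_ib_i(\theta)^2(y_i')^2\Big)^{1/2},\qquad
\eta(y,\theta)=\frac{\sum_ib_i(\theta)y_i'}{\sigma(y,\theta)},
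\]
with $0/0=0$. For fixed $\theta$ and given $|Y_1|,\ldots,|Y_n|$, the variable $\eta(Y,\theta)$ is a Rademacher sum of variance at most one. Khintchine's inequality gives $\|\eta(Y,\theta)^2\|_p\le2p$. By Lemma \ref{change},
\[
\E\eta(Y^*,\Theta)^2\le Lp .
\]
To bound $\sigma$ we separate the two factors by H\"older's inequality, as is done with fourth moments in \cite[Theorem 7.2]{AL}. By Lemma \ref{centering}(iii) and \eqref{light},
\[
\E\sigma(Y^*,\Theta)^2\le\sum_i\|b_i(\Theta)\|_s^2\|U_i\|_r^2\le L\sum_i|A_i|^2\big(1+\E|U_i|^r\big)\le L .
\]
The Cauchy--Schwarz inequality now bounds the last term of \eqref{expansion} by $L\sqrt p$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{general}]
The set $W_p^{[d]}$ is the intersection of a Euclidean ball with $d$ symmetric convex bodies, one for each direction. Its support function is the infimal convolution of theirs. So we can write $A=A^0+A^1+\cdots+A^d$ with
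\[
\sqrt p\,|A^0|+\sum_{j=1}^d\Sigma_j=\sup_{x\in W_p^{[d]}}\ip Ax\le\tn A,
\]
where $\Sigma_j$ is the sum of the Euclidean norms of the slices of $A^j$ in direction $j$. Let $E_j\subset[n]$ index the $\min(n,\lfloor p\rfloor)$ largest of these slices. Each remaining slice has norm at most $\Sigma_j/p$, so together they have Euclidean norm at most $\Sigma_j/\sqrt p$.

Decompose $A=B^0+B^1+\cdots+B^d$. Here $B^0$ is the restriction of $A$ to $E_1^c\times\cdots\times E_d^c$, and $B^j$ is its restriction to
\[
\{\ii\colon i_1\notin E_1,\ \ldots,\ i_{j-1}\notin E_{j-1},\ i_j\in E_j\}.
\]
These are product sets and all the sets $K_J$ are solid, so $\tn{B^j}\le\tn A$ for $0\le j\le d$. By the choice of the sets $E_j$ we have $\sqrt p\,|B^0|\le\tn A$. Lemma \ref{weak} therefore gives $\|\ip{B^0}{X^{[d]}}\|_p\le L\tn A$.

Let $j\ge1$. The coordinate projection of $\conv K_j$ onto $\R^{E_j}$ is a symmetric convex subset of $\conv K_j$ of dimension at most $p$. It has a $1/2$-net $\mathcal M$, in the norm it defines, with $\#\mathcal M\le5^p$. Using (A2) conditionally, and then \eqref{IH} for $B^j$, we obtain
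\begin{align*}
\|\ip{B^j}{X^{[d]}}\|_p&\le2\beta\Big\|\max_{z\in\mathcal M}|\ip{B^j}{z\otimes X^{[d]\setminus\{j\}}}|\Big\|_p\\
&\le10\beta\max_{z\in\mathcal M}\|\ip{B^j}{z\otimes X^{[d]\setminus\{j\}}}\|_p\le L\tn A .
\end{align*}
Summing over $j$ completes the induction.
\end{proof}

\section{Proofs of Theorems \ref{tails}, \ref{moments} and \ref{logconcave}}\label{deduction}

\subsection{Truncation}

Fix $p\ge2$. We consider one sequence $X=(X_i)$ of independent symmetric variables satisfying \eqref{ass}, and drop the upper index. The functions $\hat N_i$ are nondecreasing and left-continuous on $[0,\infty)$. Chebyshev's inequality gives
\begin{equation}\label{Nlog}
\hat N_i(t)\ge\ln(1+t^2).
\end{equation}
The set $K$ defined by \eqref{Kj} is therefore compact and solid. Put
\[
\tau_i=\max\{t\colon\hat N_i(t)\le p\}\ge1,\qquad\tilde X_i=\sgn(X_i)\min(|X_i|,\tau_i).
\]
Then $\p(|X_i|>\tau_i)\le e^{1-p}$. With $\delta=1/2-1/q$, H\"older's inequality gives
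\begin{equation}\label{remainder}
\|X_i-\tilde X_i\|_2\le\alpha\,\p(|X_i|>\tau_i)^{\delta}\le Le^{-\delta p}.
\end{equation}

\begin{lem}\label{adm}
The pair $(\tilde X,K)$ is admissible, with $\beta$ depending only on $q$ and $\alpha$.
\end{lem}

\begin{proof}
Write $Y=\tilde X$. Condition (A3) follows from \eqref{Nlog}. The product bound in (A1) follows from independence. The lower bound on $\E|Y_i|$ follows from $1=\E X_i^2\le1/4+\alpha^2\p(|X_i|\ge1/2)^{2\delta}$. It remains to check (A2). Fix $a\in\R^n$ and let $h=\sup_{x\in K}\ip ax$.

Let $x\in K$. The entries of $x$ of modulus at most one form a vector in $W_p^{\{1\}}$, to which Lemma \ref{block} applies. Let $v_i=|x_i|\ind{|x_i|>1}$. Since $v_i\le\tau_i$,
\[
\pi(v)=\prod_{i\colon v_i\ne0}\tfrac12\p(|X_i|\ge v_i)\ge\exp\Big(-\sum_i\hat N_i(v_i)\Big)\ge e^{-p}.
\]
So \eqref{pi} handles the remaining entries, and $h\le L\|\ip aY\|_p$.

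For the other inequality we choose weights as follows. If $a$ has at most $p$ nonzero entries, put $\zeta_i=\ind{a_i\ne0}$ and $t=0$. Otherwise put $\zeta_i=\min(1,a_i^2/t^2)$, with $t>0$ chosen so that $\sum_i\zeta_i=p$. In both cases $(\sqrt{\zeta_i})_i\in K$, whence
\[
h\ge\sum_i|a_i|\sqrt{\zeta_i}\ge\max\Big(\sum_{i\colon\zeta_i=1}|a_i|,\ tp\Big).
\]
Split $Y=Y'+Y''$ with these weights. Lemma \ref{splitting} implies that
\[
\Big\|\sum_i\zeta_i|Y_i'|^r\Big\|_p\le Lp\qquad\text{and}\qquad\|\kappa(Y)\|_{2p}\le Lp .
\]
If $\zeta_i=1$ then $|Y_i'|\le1$, and otherwise $a_i^2=t^2\zeta_i$. By Khintchine's inequality,
\[
\|\ip a{Y'}\|_{2p}\le h+t\sqrt{2p}\,\Big\|\sum_i\zeta_i(1+|Y_i'|^r)\Big\|_p^{1/2}\le h+Ltp\le Lh .
\]

Now let $v=v(Y)$. Each $\hat N_i(v_i)$ is at most $p$, because $v_i\le\tau_i$. Moreover,
\[
\sum_i\hat N_i(v_i)\le2\sum_{i\colon v_i\ne0}\big(\ln2-\ln\p(|X_i|\ge v_i)\big)=2\kappa(Y).
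\]
Divide the support of $v$ into the least possible number of groups, each with total cost $\sum\hat N_i(v_i)\le p$. All groups but at most one have cost above $p/2$, so there are at most $1+4\kappa(Y)/p$ of them. The restriction of $v$ to each group lies in $K$. Hence
\[
|\ip a{Y''}|\le2\big(1+4\kappa(Y)/p\big)h,
\]
and $\|\ip a{Y''}\|_{2p}\le Lh$.
\end{proof}

The next lemma rests on a form of Rosenthal's inequality in which the large constant is placed on the variance term; compare \cite{L97,GLZ}.

\begin{lem}\label{linear}
For $a\in\R^n$ let $Q(a)=\E|\ip a{\tilde X}|^p+\sum_i|a_i|^p\|X_i\|_p^p$. Then
\[
\tfrac12Q(a)\le\E|\ip aX|^p\le L^pQ(a).
\]
\end{lem}

\begin{proof}
The first inequality follows from the contraction principle and from the bound $\E|u+\eta|^p\ge|u|^p+\E|\eta|^p$, valid for $u\in\R$ and symmetric $\eta$.

For the second we may assume that $Q(a)<\infty$. We have $|u|+|\eta|\le\max\{(1+\delta)|u|,(1+1/\delta)|\eta|\}$. For symmetric $\eta\in L_p$, Taylor's formula thus gives
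\[
\E|u+\eta|^p-|u|^p\le p^2\,\E\eta^2(|u|+|\eta|)^{p-2}\le p^2e^{\delta p}|u|^{p-2}\E\eta^2+L^p\E|\eta|^p .
\]
We apply this successively to $\eta_i=a_i(X_i-\tilde X_i)$. Let $M=\|\sum_i\eta_i\|_p$; all partial sums have $L_p$ norm at most $M$. By \eqref{remainder} and the bound $p^2e^{-\delta p}\le L$,
\[
M^p\le L|a|^2M^{p-2}+L^p\sum_i|a_i|^p\|X_i\|_p^p .
\]
Since $|a|\le L\|\ip a{\tilde X}\|_2$, it follows that $M^p\le L^pQ(a)$. The triangle inequality completes the proof.
\end{proof}

\subsection{Independent variables}

We truncate every sequence $X^j$ as above and put $\tilde S=\ip A{\tilde X^{[d]}}$. By Lemma \ref{adm} and Theorem \ref{general},
\begin{equation}\label{trunc}
\|\tilde S\|_{2p}\sim\|\tilde S\|_p\sim\tn A_p .
\end{equation}

\begin{proof}[Proof of Theorem \ref{tails}]
By \eqref{trunc} and the Paley--Zygmund inequality, $|\tilde S|\ge L^{-1}\tn A_p$ with probability at least $e^{-Lp}$. The contraction principle, applied conditionally to each of the $d$ sequences, gives $\p(|\tilde S|\ge t)\le2^d\p(|S|\ge t)$. This proves \eqref{taillow}.

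Replacing the sequences $X^j$ by $\tilde X^j$ one at a time, we write $S-\tilde S$ as a sum of $d$ chaoses, each with one factor $X^j-\tilde X^j$. Orthogonality and \eqref{remainder} give $\|S-\tilde S\|_2\le Le^{-\delta p}|A|$. Also $|A|\le\tn A_p$, since $K_{[d]}$ contains the Euclidean unit ball. By Markov's inequality,
\[
\p\big(|S|>e\|\tilde S\|_p+\tn A_p\big)\le e^{-p}+Le^{-2\delta p}.
\]
In view of \eqref{trunc}, this is \eqref{tailup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
We apply Lemma \ref{linear} to $X^1,\ldots,X^d$ in turn, each time conditionally on the other sequences. It follows that $\E|S|^p$ lies between $2^{-d}$ and $L^p$ times
\[
\sum_{I\subset[d]}\sum_{\ii_I}\E\big|\ip{A_{\ii_I}}{\tilde X^{I^c}}\big|^p\prod_{j\in I}\|X^j_{i_j}\|_p^p .
\]
It remains to apply \eqref{trunc}, in order $d-\#I$, to each array $A_{\ii_I}$ and to take $p$-th roots.
\end{proof}

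\subsection{Log-concave vectors}

\begin{proof}[Proof of Theorem \ref{logconcave}]
Let $Y$ be one of the vectors $X^j$. By Theorem \ref{general} it suffices to show that $(Y,Z_p(Y))$ is admissible with $q=4$ and an absolute constant $\beta$. The set $Z_p(Y)$ is convex and invariant under changes of signs, hence solid. Borell's lemma gives $\|\ip aY\|_{2u}\le L\|\ip aY\|_u$ for all $u\ge1$. This yields (A2) and the lower bound on $\E|Y_i|$.

We use the inequality of Bobkov and Nazarov \cite{BN}:
\[
\p(|Y_1|\ge t_1,\ldots,|Y_n|\ge t_n)\le\exp\Big(-L^{-1}\sum_it_i\Big)\qquad\text{for }t_i\ge0.
\]
(The left-hand side is log-concave in $t$, and the inequality follows by taking the tangent of its logarithm at zero.) Integration shows that all mixed moments of the $|Y_i|$ are bounded by those of independent exponential variables of mean $L$. This gives (A1).

Expanding even powers, we also see that the moments of $\ip aY$ are dominated by those of the corresponding sum of symmetric exponential variables. So $\|\ip aY\|_p\le L(\sqrt p\,|a|+p\max_i|a_i|)$. By duality, every element of $Z_p(Y)$ has the form $x+y$ with $|x|^2\le Lp$ and $\sum_i|y_i|\le Lp$. Since $\ln(1+(x_i+y_i)^2)\le2x_i^2+2|y_i|$, condition (A3) follows.
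\end{proof}

\section{Proofs of Propositions \ref{necessary} and \ref{example}}\label{optimality}

\begin{proof}[Proof of Proposition \ref{necessary}]
Let $c=1-2/q$. Suppose that $\|X_1\|_u\le M$ for some $u\ge2$; this holds with $u=2$ and $M=1$. Given $p\ge2$, take $n=\lceil e^{2p/u}\rceil$ and $A=(1,\ldots,1)$. A vector in $K_1$ has at most $p$ entries of modulus above one. By Markov's inequality, each of them has modulus at most $Me^{p/u}$. Thus
\[
\tn A_p\le\sqrt{pn}+pMe^{p/u}\le2pMe^{p/u}.
\]
Put $t_p=2CMpe^{p/u}$. Chebyshev's inequality gives $n\p(|X_1|>t_p)\le1$. By independence, L\'evy's inequality and the assumption,
\[
\tfrac12n\,\p(|X_1|>t_p)\le\p\Big(\max_{i\le n}|X_i|>t_p\Big)\le2\p(|S|>t_p)\le2Ce^{-cp}.
\]
Hence $\p(|X_1|>t_p)\le4Ce^{-(c+2/u)p}$ for all $p\ge2$. This bounds $\|X_1\|_{u'}$, for every $u'<2+cu$, in terms of $C,q,M,u,u'$. The iterates of the map $u\mapsto2+cu$ converge to $q$, so finitely many such steps reach any exponent below $q$.
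\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
In this proof $L$ is absolute. Let $n$ be a large power of two and let $A$ be a Hadamard matrix, so that $a_{ij}=\pm1$ and $A^TA=n\,\mathrm{Id}$. Let $X_i,Y_j$ take the values $\pm1$ with probability $1/(2n)$ each, and vanish otherwise.

Let $B_u^n$ be the unit ball of $\ell_u^n$ and let $p'=p/(p-1)$. By Rosenthal's inequality and duality,
\[
Z_p(X)=Z_p(Y)\subset C_p\big(n^{-1/2}B_2^n+n^{-1/p}B_{p'}^n\big),
\]
where $C_p$ depends only on $p$. We have $B_{p'}^n\subset B_2^n$ and $\|A\|_{2\to2}=\sqrt n$. The Riesz--Thorin theorem gives $\|A\|_{p'\to p}\le n^{1/p}$. So the first term of $R_p$ is at most $4C_p^2n^{-1/p}$, which is below one for large $n$.

The sum in the second term is bounded in modulus by the number $N$ of its nonzero summands. We have $\E e^N\le\exp(e^{e-1}-1)$, so $\|N\|_p\le Lp$. The same applies to the third term. Thus $R_p\le Lp$ for large $n$.

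Let $k=\lfloor p/\ln p\rfloor\le p$. As $n\to\infty$, the probability that $X$ and $Y$ both have exactly $k$ nonzero entries tends to $(e\,k!)^{-2}\ge e^{-Lp}$. Given two such supports, $S$ is a Rademacher chaos whose coefficients form a $k\times k$ matrix $B$ of signs. Since $B/\sqrt k\in W_p^{\{1,2\}}$, Lemma \ref{block} shows that the conditional $L_p$ norm of $S$ is at least $k^{3/2}/L$. Hence $\|S\|_p\ge L^{-1}(p/\ln p)^{3/2}$ for large $n$.
\end{proof}

\end{document}
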